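\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=black,citecolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{open}{Open Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\Nash}{\mathsf{Nash}}
\newcommand{\Supp}{\mathsf{Supp}}
\newcommand{\EOL}{\mathsf{EoL}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On Communication Complexity of Exact Nash Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two players, each knowing only her own payoffs in an $N\times N$ game, wish to find a Nash equilibrium. G\"o\"os and Rubinstein (FOCS 2018) showed that they need $N^{2-o(1)}$ bits of communication, even for an approximate equilibrium. For exact equilibria no better lower bound was known, while the cost of sending a payoff matrix grows without limit with its precision. We close this gap. Finding the supports of an exact equilibrium of a game with real payoffs has communication complexity $\Theta(N^3)$, for both deterministic and randomized protocols.

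We also determine the dependence on the precision, once it exceeds a constant multiple of $\log N$ bits.
\begin{itemize}
\item For two players, finding the supports with $L$-bit payoffs takes $\Theta(N^2\min\{L,N\})$ bits. Finding an $\eps$-Nash equilibrium takes $\Theta(N^2\min\{\log\frac1\eps,N\}+N\log\frac1\eps)$ bits.
\item For any fixed number $k\ge3$ of players, the two problems take $\Theta(N^kL)$ and $\Theta(N^k\log\frac1\eps)$ bits. Thus sending all payoffs is optimal however precise they are.
\end{itemize}
The lower bounds use a composition of functions that are each known to a single player, as Ganor, Karthik C.~S., and P\'alv\"olgyi do for a locally computable Brouwer function.
\end{abstract}

\section{Introduction}

Every finite game has a mixed equilibrium \cite{N51}, but a player who sees only her own payoffs cannot in general locate one by herself. The number of bits that the players must exchange is a basic measure of how hard an equilibrium is to reach. As observed by Conitzer and Sandholm \cite{CS04} and by Hart and Mansour \cite{HM10}, it bounds from below the convergence time of every uncoupled learning procedure.

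Babichenko and Rubinstein \cite{BR17} proved the first polynomial lower bound for finding a mixed equilibrium of an $N\times N$ game. G\"o\"os and Rubinstein \cite{GR18} raised it to $N^{2-o(1)}$. These bounds hold for a constant approximation, where $O(N^2)$ bits suffice. For \emph{exact} equilibria the picture was much less complete. If payoffs have $L$ bits, then sending a matrix costs $O(N^2L)$ bits, and for real payoffs this gives no bound at all. To our knowledge, no lower bound beyond $N^{2-o(1)}$ was known for any $L$. This leaves open whether the complexity is governed by the number of payoffs or by the number of their digits.

An exact equilibrium may take many bits to write down, and a lower bound on that ground would say little. We therefore ask the players only for its \emph{supports}, an output of $2N$ bits. In a two-player game this is the essential part of the task: given the supports, each player can compute an equilibrium strategy of her opponent by a linear program in her own payoffs. We denote this problem, for $k$ players with $N$ actions and $L$-bit payoffs, by $\Supp_{k,N,L}$, where $L=\infty$ stands for real payoffs. We write $\CC$ for randomized communication complexity.

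\begin{theorem}\label{thm:exact}
There is a constant $C$ such that for all $C\log N\le L\le\infty$,
\[\CC(\Supp_{2,N,L})=\Theta\big(N^2\min\{L,N\}\big).\]
In particular, $\CC(\Supp_{2,N,\infty})=\Theta(N^3)$.
\end{theorem}

So up to $\Theta(N)$ digits per payoff, no protocol beats sending a matrix by more than a constant factor, and further digits add nothing to the cost. All upper bounds in this paper are deterministic.

\subsection{Approximate Equilibria of High Precision}

Let $\Nash_{k,N,\eps}$ be the problem of finding an $\eps$-Nash equilibrium of a game with payoffs in $[0,1]$. We determine its complexity for two players from inverse polynomial $\eps$ downwards.

\begin{theorem}\label{thm:approx}
There is a constant $C$ such that for all $0<\eps\le N^{-C}$,
\[\CC(\Nash_{2,N,\eps})=\Theta\big(N^2\min\{\log\tfrac1\eps,N\}+N\log\tfrac1\eps\big).\]
\end{theorem}

The complexity grows linearly in $\log\frac1\eps$ until $\eps$ is about $2^{-N}$. It then stays at $\Theta(N^3)$ until $\eps$ is about $2^{-N^2}$. After that, the cost of transmitting a mixed strategy dominates.

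\subsection{Three or More Players}

The ceiling of $N^3$ is special to two players. A third player makes it possible to multiply a payoff of one player by a payoff of another inside the game, and then all the digits matter.

\begin{theorem}\label{thm:many}
For every fixed $k\ge3$ there is a constant $C$ such that for all finite $L\ge C\log N$ and all $0<\eps\le N^{-C}$,
\[\CC(\Supp_{k,N,L})=\Theta(N^kL)\qquad\text{and}\qquad\CC(\Nash_{k,N,\eps})=\Theta\big(N^k\log\tfrac1\eps\big).\]
\end{theorem}

In particular, for three players with real payoffs and large $N$, no protocol of bounded length finds the supports of an equilibrium.

\subsection{Proof Outline}

Our use of composition has a precedent in the work of Ganor, Karthik C.~S., and P\'alv\"olgyi \cite{GKP21}, who answered a question of Roughgarden and Weinstein \cite{RW16} on fixed points of composed functions. They consider a Brouwer function whose value at each point depends on $r$ bits of each player, and they write it as a composition of two private maps. The first map lists the answers for all $2^r$ possible values of the second player's bits, and the second map selects the correct answer. The selection has to be prescribed only on well-formed lists, and it is extended elsewhere. The passage to a game then becomes a separate step.

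Their reduction enlarges the dimension by a factor of about $2^r$, and it yields an $N^{\Omega(1)}$ bound for Nash equilibria. For a cubic bound we need $r=\Theta(N)$. We work one digit at a time, with a function that is linear in the second player's digits, and the selection made by each digit resembles theirs. The proof has the following steps.

\begin{enumerate}
\item We take an End of a Line problem on $M$ vertices and hide each pointer in the $\lambda$-th and nearby binary places of a real inner product. We prove a lower bound of $M\lambda$ bits, with no logarithmic loss. The gadget and its Fourier analysis are modeled on the work of Hatami, Hosseini, and Lovett \cite{HHL22}. The direct sum step uses the conditioning of \cite{BJKS04,BBCR13}, and the symmetry between two paths comes from the block sensitivity argument of \cite{GR18}.
\item We compute a pointer by a composition of small stages, each depending on the input of at most one player. For every digit of the second player's numbers, the two possible contributions to the inner product are made available, and the digit selects one. This takes $O(\lambda)$ actions. With three players a single layer of multiplications replaces the digits. As in \cite{GR18}, the name of a vertex is split among the actions of the players, so that $M=\Theta(N^k)$.
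\item We close the composition into a loop whose equilibria reveal an end of a line. The loop has only two pointer lookups, and it needs them to be correct only on well-formed inputs. It moves forward on the lines and backward elsewhere, in the spirit of Hirsch, Papadimitriou, and Vavasis \cite{HPV89}.
\item We turn the loop into a game, using arithmetic gates as in \cite{DGP09,CDT09}, three-valued logic as in \cite{DFHM22}, and imitation as in \cite{MT05}.
\end{enumerate}

The upper bound of $O(N^3)$ follows by counting the combinatorial types of best response polyhedra, in the way that Goodman and Pollack \cite{GP86} counted polytopes.

\subsection{Related Works}

\noindent\textbf{Communication Complexity.}
The closest earlier results are those of \cite{BR17,GR18,GKP21} discussed above. Conitzer and Sandholm \cite{CS04} proved an $\Omega(N^2)$ bound for deciding whether a \emph{pure} equilibrium exists. Hart and Mansour \cite{HM10} proved bounds for exact equilibria that are exponential in the number of players. For large constant $\eps$, polylogarithmic communication suffices \cite{CDF19}.

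\noindent\textbf{Query Complexity.}
Fearnley and Savani \cite{FS16} proved a deterministic $\Omega(N^2)$ bound for approximate equilibria. A query reveals a whole payoff, so $O(N^2)$ queries always suffice, and our cubic bound has no counterpart in that model. Three-valued circuits with oracle gates were recently used for query lower bounds in min-max optimization \cite{BCCH26}.

\noindent\textbf{Computational Complexity.}
Exact equilibrium computation is \textsf{PPAD}-complete for two players \cite{DGP09,CDT09} and \textsf{FIXP}-complete for three \cite{EY10}. Theorems~\ref{thm:exact} and~\ref{thm:many} show an unconditional difference between two and three players.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:problems} defines the problems and proves the upper bounds. Section~\ref{sec:eol} carries out Step~1 of the outline, and Section~\ref{sec:networks} prepares Step~4. Section~\ref{sec:lower} carries out Steps~2 and~3 and completes the proofs of the three theorems.

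\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. The number of players $k\ge2$ is fixed, and $N$ is sufficiently large in terms of $k$. Implicit constants may depend on $k$ only.

\begin{definition}[Equilibria]
A profile of mixed strategies is an $\eps$-Nash equilibrium if no player gains more than $\eps$ by deviating. It is $\delta$-well-supported if every action played with positive probability earns within $\delta$ of a best response.
\end{definition}

The following conversion is standard (cf.\ \cite{CDT09}).

\begin{proposition}\label{prop:prune}
In a $k$-player game with payoffs in $[0,1]$, every $\eps$-Nash equilibrium with $0<\eps<1$ can be made $(2k-1)\sqrt\eps$-well-supported by deleting actions of total probability at most $\sqrt\eps$ from each strategy and renormalizing.
\end{proposition}
\begin{proof}
Delete the actions that earn more than $\sqrt\eps$ below a best response. By Markov's inequality they have probability at most $\sqrt\eps$. Each strategy moves by at most $\sqrt\eps$ in total variation, so the payoff of each action changes by at most $(k-1)\sqrt\eps$.
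\end{proof}

\begin{theorem}[\cite{W68,PR93}; see \cite{A95}]\label{thm:warren}
Let $f_1,\dots,f_s$ be real polynomials of degree at most $d$ in $v\le s$ variables. The vector of their signs, an element of $\{-,0,+\}^s$, takes at most $(8eds/v)^v$ values on $\R^v$.
\end{theorem}

We write $h$ for differential entropy. We apply it only to variables with bounded densities on a unit cube, possibly conditioned on a finite transcript. These entropies are finite and nonpositive, they obey the chain rule, and conditioning does not increase them.

\section{Nash Equilibrium Communication Problems}\label{sec:problems}

Each player knows her own payoffs. The players write on a common blackboard and have public coins. The measure $\CC$ is the least worst-case number of bits with which they succeed with probability at least $2/3$ on every input.

\begin{definition}[Approximate Equilibrium Problem]
In $\Nash_{k,N,\eps}$, each of $k$ players has $N$ actions and payoffs in $[0,1]$. Each player outputs a mixed strategy, and together these must form an $\eps$-Nash equilibrium.
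\end{definition}

\begin{definition}[Support Problem]
In $\Supp_{k,N,L}$, the payoffs are multiples of $2^{-L}$ in $[0,1]$, or arbitrary numbers in $[0,1]$ if $L=\infty$. Each player outputs a set of her actions, and these sets must be the supports of a single exact Nash equilibrium.
\end{definition}

A player need only output her own part of the answer. This convention strengthens the lower bounds. In the protocols below, all players learn the whole answer.

\begin{lemma}\label{lem:trivial}
$\Supp_{k,N,L}$ has a deterministic protocol with $O(N^kL)$ bits. For $\eps\le1/2$, $\Nash_{k,N,\eps}$ has one with $O(N^k\log\frac1\eps)$ bits.
\end{lemma}
\begin{proof}
All players announce their payoffs, rounded to within $\eps/2$ in the second problem. They then select an equilibrium of the announced game by a fixed rule.
\end{proof}

\begin{lemma}\label{lem:cubic}
$\Supp_{2,N,\infty}$ has a deterministic protocol with $O(N^3)$ bits. For $\eps\le1/N$, $\Nash_{2,N,\eps}$ has one with $O(N^3+N\log\frac1\eps)$ bits.
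\end{lemma}
\begin{proof}
Let $A$ be the matrix of the row player, Alice. Let $\mathcal F(A)$ be the family of pairs $(I,J)$ of nonempty sets for which some mixed strategy $y$ with support $J$ makes every row of $I$ a best response. The column player, Bob, defines a family $\mathcal F'(B)$ from his matrix with the roles of rows and columns exchanged. The support pairs of equilibria are exactly the members of $\mathcal F(A)\cap\mathcal F'(B)$.

We show that $\mathcal F(A)$ takes only $2^{O(N^3)}$ values. Consider the polyhedron
\[\Big\{(y,u)\in\R^{N+1}:\ y\ge0,\ \sum_jy_j=1,\ (Ay)_i\le u\text{ for all }i\Big\}.\]
Its points at which the rows of $I\neq\emptyset$ are tight and $y$ vanishes outside $J$ form a bounded, possibly empty, face. Hence $(I,J)\in\mathcal F(A)$ if and only if the supports of the vertices of this face cover $J$. So $\mathcal F(A)$ is determined by the list of the sets of constraints that are tight at the vertices.

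Write the constraints, with their right-hand sides, as a $(2N+1)\times(N+2)$ matrix. A vertex is defined by $N+1$ constraints, including the equation, whose coefficient minor is nonzero. By Cramer's rule, the slack of any other constraint at the point so defined is a quotient of two minors, up to a sign independent of $A$. The signs of the minors therefore determine the list. There are at most $2^{3N+3}$ minors, and they have degree at most $N+2$ in the $N^2$ entries of $A$. Theorem~\ref{thm:warren} gives $2^{O(N^3)}$ sign vectors.

Alice sends the index of $\mathcal F(A)$, and Bob replies with a pair in $\mathcal F(A)\cap\mathcal F'(B)$. This solves the support problem. For the second problem, Alice then computes a witness $y$ for this pair and Bob computes a witness $x$, so that $(x,y)$ is an equilibrium. Each sends a distribution within $\ell_1$ distance $\eps/4$ of the witness, using $O(N\log(N/\eps))$ bits. The resulting profile is an $\eps$-Nash equilibrium.
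\end{proof}

\section{Lower Bound on End of a Line}\label{sec:eol}

Fix $D=48000$. Let $m\ge3$ and $\lambda\ge\max\{2m,\lambda_0\}$ be integers, where $\lambda_0$ is a sufficiently large absolute constant. Put
\[M=2^m,\qquad\tau=2^{-\lambda},\qquad\kappa=1000\lambda.\]
The \emph{vertices} are $0,\dots,M-1$, identified with $m$-bit strings. The \emph{source} is $s=0$.

A \emph{share} of Alice is a pair $(x,w)\in[0,1]^D\times[0,1]$, and a share of Bob is a vector $y\in[0,1]^D$. The two shares \emph{encode} the vertex $j$ if
\begin{equation}\label{eq:gadget}
\frac1\tau\Big(w-\frac{\ip xy}{2D}\Big)\in\Big[j,\,j+\frac18\Big].
\end{equation}

\begin{definition}[End of a Line Problem]
In $\EOL_{m,\lambda}$, for every vertex $v$, Alice and Bob hold shares that encode a vertex $S(v)$ and shares that encode a vertex $P(v)$. The pair $(u,v)$ is an edge if $S(u)=v$, $P(v)=u$, and $v\ne s$. A solution is a vertex with no outgoing edge, or a vertex other than $s$ with no incoming edge. The transcript must determine a solution.
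\end{definition}

Protocols for this problem are assumed Borel measurable in the inputs. The protocols produced by our reduction have this property.

\begin{theorem}\label{thm:eol}
$\CC(\EOL_{m,\lambda})>M\lambda$.
\end{theorem}

To draw random shares of a vertex $j$, choose $x$ and $y$ uniformly and set $w=\ip xy/2D+\tau(j+\xi)$. Here $\xi$ is the sum of two independent uniform variables on $[0,1/16]$. Note that $w\in[0,1]$. The shares have density
\[\rho_j(x,w,y)=\psi\big(w-\ip xy/2D-\tau j\big),\]
where $\psi\le16/\tau$ is the triangular density of $\tau\xi$.

A \emph{block} consists of independent shares of two vertices $z=(j^1,j^2)$. Alice's part is $X=(x^1,w^1,x^2,w^2)$ and Bob's part is $Y=(y^1,y^2)$. Its density $\rho_z(X,Y)$ is at most $2^{2\lambda+8}$. We first show that product distributions that are not too concentrated cannot tell blocks apart.

\begin{lemma}\label{lem:smooth}
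Let $a(X)$ and $b(Y)$ be nonnegative functions, each with integral at most $1$ and bounded by $2^{2\kappa}$. For any two pairs of vertices $z$ and $z'$,
\[\Big|\int a(X)\,b(Y)\,(\rho_z-\rho_{z'})(X,Y)\,dX\,dY\Big|\le\frac1{100}.\]
\end{lemma}
\begin{proof}
Write $\chi(t)=e^{2\pi it}$. For $\theta\in\R^2$ let $\|\theta\|=\max\{|\theta_1|,|\theta_2|\}$ and
\[B(\theta)=\int a(X)\,b(Y)\prod_{l=1}^2\chi\Big(\theta_l\big(w^l-\ip{x^l}{y^l}/2D\big)\Big)\,dX\,dY.\]
The function $\psi$ is continuous, and its Fourier transform is integrable and bounded by $1$. By Fourier inversion, the quantity in the lemma is at most
\[\int\big|\chi(-\tau\ip\theta z)-\chi(-\tau\ip\theta{z'})\big|\,|B(\theta)|\,d\theta\le4\pi\tau M\int\|\theta\|\,|B(\theta)|\,d\theta.\]

Clearly $|B(\theta)|\le1$. For a second bound, consider the operator on $L^2([0,1]^D)$ with kernel $\chi(-\theta_l\ip xy/2D)$. Its norm is at most $1$. It is a restriction of a dilated Fourier transform, so by Plancherel's theorem its norm is also at most $(2D/|\theta_l|)^{D/2}$. Integrating out $w^1,w^2$ against a function of modulus one does not increase the $L^2$ norm of $a$. Moreover, $\|a\|_2,\|b\|_2\le2^\kappa$. Taking the tensor product of the two operators, we get
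\[|B(\theta)|\le\min\big\{1,(R/\|\theta\|)^{D/2}\big\},\qquad R=2D\cdot2^{4\kappa/D}=2D\cdot2^{\lambda/12}.\]
Hence
\[\int\|\theta\|\,|B(\theta)|\,d\theta\le\int_0^\infty8t^2\min\{1,(R/t)^{D/2}\}\,dt\le4R^3.\]
As $\tau M\le2^{-\lambda/2}$, the total is at most $128\pi D^32^{-\lambda/4}$, which is at most $1/100$ for $\lambda\ge\lambda_0$.
\end{proof}

Next, we show that a short protocol does not notice a change in a random block.

\begin{lemma}\label{lem:block}
Let the input consist of $M$ independent blocks $(X_u,Y_u)$ with densities $\rho_{z_u}$, and write $\Pr$ for this experiment. Fix a pair $z'$, and write $\Pr_u$ for the experiment in which block $u$ has density $\rho_{z'}$ instead. Let $\Pi$ be the transcript of a deterministic protocol with at most $M\lambda$ bits. For every set $\mathcal E$ of transcripts,
\[\frac1M\sum_u{\Pr}_u[\Pi\in\mathcal E]\ge\Pr[\Pi\in\mathcal E]-\frac1{50}.\]
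\end{lemma}
\begin{proof}
Let $\omega_u=(X_{<u},Y_{>u},\Pi)$, and let $\mathbf X,\mathbf Y$ be the two full inputs. Under $\Pr$,
\begin{align*}
\sum_uh(X_u\mid\omega_u)&\ge\sum_uh(X_u\mid X_{<u},\mathbf Y,\Pi)=h(\mathbf X\mid\mathbf Y,\Pi)\\
&\ge h(\mathbf X,\mathbf Y)-h(\mathbf Y)-M\lambda\ \ge\ -M(3\lambda+8).
\end{align*}
The last step uses $h(\mathbf Y)\le0$ and the bound on the density of a block. Applying the chain rule in the reverse order gives the same bound for $\sum_uh(Y_u\mid\omega_u)$.

Fix $u$ and write $\omega=\omega_u$. Let $\nu$ be the experiment in which block $u$ is uniform on its cube and the other blocks are unchanged. The experiments $\Pr$ and $\Pr_u$ have densities $\rho_{z_u}(X_u,Y_u)$ and $\rho_{z'}(X_u,Y_u)$ with respect to $\nu$. Under $\nu$, the two inputs are independent given $(X_{<u},Y_{>u})$. They remain independent when we also condition on $\Pi$, because a transcript is a rectangle. So, given $\omega$, the variables $X_u$ and $Y_u$ are independent under $\nu$, with some densities $a_\omega$ and $b_\omega$.

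Let $\mathcal G_u$ be the event that $a_\omega(X_u)\le2^{2\kappa}$ and $b_\omega(Y_u)\le2^{2\kappa}$. Let $\tilde a_\omega$ and $\tilde b_\omega$ be these densities set to zero wherever they exceed $2^{2\kappa}$. Then
\[\Pr[\Pi\in\mathcal E,\ \mathcal G_u]=\E_\nu\Big[\ind[\Pi\in\mathcal E]\int\tilde a_\omega\,\tilde b_\omega\,\rho_{z_u}\Big],\]
and the same formula holds for $\Pr_u$ with $\rho_{z'}$. Lemma~\ref{lem:smooth} gives
\begin{equation}\label{eq:compare}
{\Pr}_u[\Pi\in\mathcal E]\ge\Pr[\Pi\in\mathcal E]-\Pr[\neg\mathcal G_u]-1/100.
\end{equation}

It remains to bound $\Pr[\neg\mathcal G_u]$. Let $p_\omega$ be the density of $X_u$ given $\omega$ under $\Pr$. The variable $\log p_\omega(X_u)$ has mean $-h(X_u\mid\omega)$. Its negative part has mean at most $1$, since $t\log(1/t)\le1$ on $[0,1]$. Also, $a_\omega(X_u)/p_\omega(X_u)$ has mean at most $1$. Two applications of Markov's inequality yield
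\begin{align*}
\Pr[a_\omega(X_u)>2^{2\kappa}]&\le\Pr[p_\omega(X_u)>2^\kappa]+\Pr[a_\omega(X_u)>2^\kappa p_\omega(X_u)]\\
&\le\frac{1-h(X_u\mid\omega)}\kappa+2^{-\kappa}.
\end{align*}
The same holds for $Y_u$. The average of $\Pr[\neg\mathcal G_u]$ over $u$ is thus at most $2\big((3\lambda+9)/\kappa+2^{-\kappa}\big)\le1/100$. Averaging \eqref{eq:compare} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eol}]
Suppose that a protocol with at most $M\lambda$ bits exists. An assignment of the pointers $S$ and $P$ will always be given to it through independent random shares.

For a permutation $\pi$ of the vertices, put $t_\pi=\pi^{-1}(s)$. Let $G_\pi$ be the assignment $S=\pi$, $P=\pi^{-1}$, except that $P(s)=s$. Its only solution is $t_\pi$. Group the $2M$ pointers into the $M$ blocks $(S(u),P(\pi(u)))$. Let $G_{\pi,u}$ be obtained from $G_\pi$ by changing block $u$ to $(s,s)$.

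Apply Lemma~\ref{lem:block} for each $\pi$ and each fixing of the coins, and average. For uniformly random $\pi$ and $u$, we find that on $G_{\pi,u}$ the protocol outputs $t_\pi$ with probability at least $2/3-1/50>5/8$.

Now let $u\ne t=t_\pi$, and let $\pi'$ be $\pi$ with the images of $u$ and $t$ exchanged. The map $(\pi,u)\mapsto(\pi',t)$ is an involution on such pairs, and $t_{\pi'}=u$. Furthermore $G_{\pi',t}=G_{\pi,u}$. Indeed, both have $S(t)=S(u)=P(s)=P(\pi(u))=s$, and both agree with $\pi$ and $\pi^{-1}$ elsewhere. On this common input distribution, the outputs $t_\pi$ and $t_{\pi'}$ are disjoint events. So the probability above is at most $1/2+1/M\le5/8$, a contradiction.
\end{proof}

\section{Networks and Games}\label{sec:networks}

\subsection{Simulating a Network by a Game}

\begin{definition}[Network]
A network is a finite set of nodes divided into $k$ parts. Each node has a finite set of actions, and its payoff is a sum of terms. A term is a real function of the node's own action and of the actions of at most one node from each other part. The weight of the network is the maximum, over its nodes, of the sum of the supremum norms of the node's terms.
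\end{definition}

An \emph{$\eta$-equilibrium} of a network is an $\eta$-well-supported profile of independent mixed strategies of its nodes. A node is \emph{settled on} $a$ if it plays $a$ with probability one, and it is \emph{settled} if this holds for some $a$. We use the same words for tuples of nodes.

\begin{lemma}\label{lem:embed}
Let $K\ge2$, $\Lambda\ge1$, and $0<\eta\le1$. Suppose that a network has weight at most $\Lambda$, and that each part has at most $K$ nodes with at most $N-K$ actions in total. Then there are a number $\eps_*=(\eta/K\Lambda)^{O(1)}$ and a $k$-player game with $N$ actions and payoffs in $[0,1]$ with the following properties.
\begin{enumerate}
\item The payoffs of player $p$ depend on no terms other than those of the nodes in part $p$.
\item Change every payoff by at most $\eps_*$. Every $\eps_*$-Nash equilibrium of the resulting game induces an $\eta$-equilibrium of the network.
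\item If a node of part $p$ is settled in the induced equilibrium, player $p$ can read its action from her own strategy, by a fixed rule. For an exact equilibrium, her support suffices.
\end{enumerate}
\end{lemma}
\begin{proof}
Add nodes with a single action so that each part has exactly $K$ nodes, indexed by $\mathbb Z_K$. Player $p$ chooses a node $i_p$ of part $p$ together with one of its actions. We duplicate actions to have exactly $N$, and we merge duplicates in the analysis. Put
\[\zeta=\frac\eta{8kK\Lambda},\qquad\alpha=\frac\zeta{4K^k\Lambda},\qquad\delta=\frac{\alpha\eta}2,\qquad\eps_*=\Big(\frac\delta{11k}\Big)^2.\]
Let $\sigma_k=1$ and $\sigma_p=0$ for $p<k$, and read $p+1$ cyclically. Define
\[G_p=\ind[i_{p+1}=i_p+\sigma_p]+\alpha\sum_\varphi K^{|\varphi|}\,\varphi\cdot\ind[\text{all nodes on which $\varphi$ depends are chosen}].\]
The sum is over the terms $\varphi$ of node $i_p$, and $|\varphi|$ is the number of other nodes on which $\varphi$ depends. The second summand has absolute value at most $\zeta/4$. The payoff of player $p$ is $(G_p+1)/3$.

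Consider a $\delta$-well-supported profile for the functions $G_p$, and let $\mu_p$ be the distribution of $i_p$. If $\mu_p(i)>0$, then
\begin{equation}\label{eq:imitate}
\mu_{p+1}(i+\sigma_p)\ge\max_j\mu_{p+1}(j)-\delta-\zeta/2\ge\max_j\mu_{p+1}(j)-\zeta>0.
\end{equation}
Going once around the players shows that the support of $\mu_1$ is closed under adding $1$. So every $\mu_p$ has full support, and \eqref{eq:imitate} gives $|\mu_p(i)-1/K|\le\zeta$ for all $p$ and $i$.

Give each node the conditional distribution of its action. A product of at most $k-1$ numbers $K\mu_p(i)$ is within $2kK\zeta$ of $1$. Hence the expected second summand of $G_p$, divided by $\alpha$, is within $2kK\zeta\Lambda=\eta/4$ of the payoff in the network. The first summand does not depend on the action chosen within a node. Therefore the nodes are in a $(\delta/\alpha+\eta/2)$-equilibrium, that is, in an $\eta$-equilibrium.

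An $\eps_*$-Nash equilibrium of the perturbed game is a $3\eps_*$-Nash equilibrium of the original game. Proposition~\ref{prop:prune} turns it into a profile that is $\delta$-well-supported for the $G_p$. The deleted probability is at most $\sqrt{3\eps_*}<1/(4K)$, while each node has probability at least $1/K-\zeta$ after the deletion. So the action of a settled node is its most likely action in the original strategy. Finally, an exact equilibrium of the perturbed game is already $\delta$-well-supported for the $G_p$. Nothing needs to be deleted, and a settled node has only one action in the support.
\end{proof}

\subsection{Gates}\label{sec:gates}

Fix an $\eta$-equilibrium with $\eta\le1/10$. A \emph{bit} is a node $\mathsf b$ with actions $0$ and $1$, and $[\mathsf b]$ is the probability that it plays $1$. A bit has \emph{gain} $F$ if its expected payoff is $F$ for action $1$ and zero for action $0$. It is then settled on $1$ if $F>\eta$, and on $0$ if $F<-\eta$. A \emph{form avoiding part $p$} is a linear combination of products of values $[\mathsf b]$, where the bits in each product lie in distinct parts other than $p$. The empty product is allowed. Such a form is a legal gain for a bit of part $p$.

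\medskip\noindent\textbf{Readers.}
Let $\mathsf u_1,\dots,\mathsf u_r$ be nodes with fewer than $1/\eta$ actions each. A \emph{reader} plays a tuple $(a_1,\dots,a_r)$ and earns $\sum_i\Pr[\mathsf u_i\text{ plays }a_i]$. Every tuple that it plays lies in the product of the supports of the $\mathsf u_i$. Otherwise, replacing some $a_i$ by a most likely action would gain more than $\eta$. A reader of one node is called a \emph{copy}. If some $\mathsf u_i$ lies in the part of the reader, we interpose a copy in another part, which preserves the stated property.

\medskip\noindent\textbf{Logic gates.}
Let $g$ be a Boolean function of the actions of $O(1)$ such nodes. Take a reader of these nodes, and an output bit in another part with gain $\E g-1/2$, where $g$ is evaluated on the reader's tuple. If $g$ is constant on the product of the supports, the output is settled on that constant. Thus a Boolean circuit of logic gates is settled on the correct value when its inputs are settled. In addition, a conjunction is settled on $0$ as soon as one of its inputs is.

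\medskip\noindent\textbf{Arithmetic gates.}
Let $F$ be a form avoiding part $p$, and let $F^\circ$ be the point of $[0,1]$ nearest to $F$. Take a bit $\mathsf c$ in part $p$ with gain $F-[\mathsf z]$, and an output bit $\mathsf z$ in another part with gain $[\mathsf c]-1/2$. Then $|[\mathsf z]-F^\circ|\le\eta$. Indeed, if $[\mathsf z]<F^\circ-\eta$, then $\mathsf c$ and hence $\mathsf z$ are settled on $1$, which is impossible. The other direction is symmetric.

\medskip\noindent\textbf{Table gates.}
Let $k$ divide $m$, and let $T:\{0,1\}^m\to[0,1]$ be known to player $p$. The input of the gate is an \emph{address} of $m$ bits, cut into $k$ equal segments. For each $p'\ne p$, a reader in part $p'$ reads segment $p'$. A node in part $p$ plays a pair $(a,c)\in\{0,1\}^{m/k}\times\{0,1\}$ and earns
\[3\sum_i\Pr[\text{bit $i$ of segment $p$ plays }a_i]+c\,\big(\E\,T-[\mathsf z]\big).\]
Here $T$ is evaluated on the string formed by $a$ and the actions of the $k-1$ readers, and copies are interposed as before. The output bit $\mathsf z$ lies in any part other than $p$ and has gain $\Pr[c=1]-1/2$.

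Suppose that the address is settled on $v$. Then the readers are settled on their segments. The string $a$ is settled on segment $p$, because correcting it gains at least $3-2>\eta$. The argument for arithmetic gates now gives $|[\mathsf z]-T(v)|\le\eta$. Only the node in part $p$ has a payoff that depends on $T$.

\medskip\noindent\textbf{Digit gates.}
Let $F$ be a form avoiding part $p$. Take bits $\mathsf b_{r-1},\dots,\mathsf b_0$ in part $p$, with copies $\mathsf b'_l$ in another part. Let $\mathsf b_l$ have gain
\[F-\sum_{l'>l}2^{l'}[\mathsf b'_{l'}]-2^l+\frac12.\]
If $F$ is within $1/4$ of an integer $0\le j<2^r$, then these bits are settled on the binary digits of $j$. To see this, argue by downward induction on $l$. The gain of $\mathsf b_l$ is within $1/4$ of $(j\bmod2^{l+1})-2^l+1/2$. So it is at least $1/4$ if digit $l$ of $j$ is $1$, and at most $-1/4$ otherwise.

\section{Lower Bound on Nash Problems}\label{sec:lower}

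Fix an instance of $\EOL_{m,\lambda}$ with $k$ dividing $m$. Player $1$ holds Alice's shares and player $2$ holds Bob's. Put $\eta=2^{-\lambda-7}$. We build a network in which only the table gates depend on the instance. All statements below concern an arbitrary $\eta$-equilibrium.

\subsection{Computing a Pointer by Composition}

\begin{lemma}\label{lem:lookup}
There is a subnetwork with $m$ input bits and $m$ output bits such that, if the input is settled on $v$, the output is settled on $S(v)$. It has $2D+1$ table gates and weight $2^{O(\lambda)}$. Its remaining nodes have $O(1)$ actions each. It has $O(\lambda)$ nodes if $k=2$, and $O(m)$ nodes if $k\ge3$. The same holds for $P$.
\end{lemma}
\begin{proof}
Let $(x,w)$ and $y$ be the shares of $S(v)$. Table gates of player $1$ provide bits $\mathsf x_1,\dots,\mathsf x_D,\mathsf w$ in part $2$ whose values are within $\eta$ of $x_1,\dots,x_D,w$. We construct a form $F$ avoiding part $1$ that is within $1/8$ of the left side of \eqref{eq:gadget}. It is then within $1/4$ of $S(v)$, and a digit gate in part $1$ gives the output.

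Suppose first that $k\ge3$. Table gates of player $2$ provide bits $\mathsf y_i$ in part $3$ with $|[\mathsf y_i]-y_i|\le\eta$. Take
\[F=\frac1\tau\Big([\mathsf w]-\frac1{2D}\sum_i[\mathsf x_i][\mathsf y_i]\Big).\]
The error is at most $2\eta/\tau=1/64$.

Now let $k=2$ and $r=\lambda+5$. Player $2$ rounds each $y_i$, by at most $2^{-r}$, to a multiple $\tilde y_i$ of $2^{-r}$ in $[0,1)$. His table gates provide bits $\mathsf y_i$ in part $1$ with $|[\mathsf y_i]-\tilde y_i|\le\eta$. Since $2^r\eta=1/4$, a digit gate for the form $2^r[\mathsf y_i]$ gives bits $\mathsf b_{i,l}$ in part $2$ that are settled on the digits $b_{i,l}$ of $2^r\tilde y_i$.

Each digit now selects between $0$ and $x_i$. An arithmetic gate for the form $[\mathsf x_i]+[\mathsf b_{i,l}]-1$ gives a bit $\mathsf z_{i,l}$ in part $2$ with $|[\mathsf z_{i,l}]-x_ib_{i,l}|\le2\eta$. Take
\[F=\frac1\tau\Big([\mathsf w]-\frac1{2D}\sum_i\sum_{l<r}2^{l-r}[\mathsf z_{i,l}]\Big).\]
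The error is at most $(2\eta+2^{-r-1})/\tau=1/32$. In both cases the size and weight bounds follow from the construction.
\end{proof}

Nothing is claimed about the output when the input is not settled. The loop below never needs such a claim.

\subsection{Closing the Loop}

The loop has two registers that pass a vertex back and forth, and a point in the plane that decides which register is being written.

\medskip\noindent\textbf{Registers.}
The registers $U$ and $V$ consist of $m$ bits each. For each bit $\mathsf b$ of $U$, add three bits in another part, with gains
\[[\mathsf b]-\tfrac12,\qquad[\mathsf b]-\tfrac34,\qquad\tfrac14-[\mathsf b].\]
The bits of the first kind form a tuple $\bar U$. Let $c_U$ be the conjunction, over all $\mathsf b$, of the disjunction of the other two bits. Define $\bar V$ and $c_V$ in the same way. The following properties hold for $U$, and likewise for $V$.
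\begin{itemize}
\item[(R1)] If $U$ is settled on $u$, then $\bar U$ is settled on $u$ and $c_U$ is settled on $1$.
\item[(R2)] If $c_U$ is not settled on $0$, then $\bar U$ is settled.
\end{itemize}
For (R2), note that every $[\mathsf b]$ is then at least $3/4-\eta$ or at most $1/4+\eta$.

Apply Lemma~\ref{lem:lookup} to $\bar U$ for $S$ and to $\bar V$ for $P$, and call the outputs $S(\bar U)$ and $P(\bar V)$. Circuits of $O(m)$ logic gates compute the conjunctions
\begin{align*}
c_E&=c_U\wedge c_V\wedge(S(\bar U)=\bar V)\wedge(P(\bar V)=\bar U)\wedge(\bar V\ne s),\\
c_=&=c_U\wedge c_V\wedge(\bar U=\bar V),\\
c_s&=c_V\wedge(\bar V=s).
\end{align*}

\medskip\noindent\textbf{Modes.}
Let $\gamma=10^{-3}$. Fix a finite set $Q\subset\R^2\setminus\{0\}$ in the disk of radius $2$ about the origin, such that every point of the disk is within $\gamma/2$ of $Q$. Norms are now Euclidean. A \emph{phase} node has action set $Q$. As $\lambda\ge\lambda_0$, we have $\eta<1/|Q|$ and $\eta\le\gamma^2/2$.

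Call $q\in Q$ \emph{outer} if $\|q\|\ge1/2$, and \emph{right} if its first coordinate satisfies $q_1>-1/4$. Each $q$ has a \emph{mode}.
\begin{itemize}
\item If $\|q\|<1/8$, the mode is $0$. If $1/8\le\|q\|<1/2$, the mode is $4$.
\item If $q$ is outer, the mode depends on its angle. It is $3$ on $[-135^\circ,0^\circ)$ and $4$ on $[0^\circ,135^\circ)$. On the six consecutive $15^\circ$ arcs of $[135^\circ,225^\circ)$ it is $5,6,7,8,1,2$.
\end{itemize}
The mode prescribes where each register takes its value from, and it names a test bit:
\[
\begin{array}{c|ccccccccc}
\text{mode}&0&1&2&3&4&5&6&7&8\\\hline
U&\bar U&\bar U&\bar U&P(\bar V)&P(\bar V)&\bar V&\bar V&\bar U&\bar U\\
V&s&S(\bar U)&S(\bar U)&\bar V&\bar V&\bar V&\bar V&\bar U&\bar U\\
\text{test}&-&c_U&c_E&c_E&c_V&c_V&c_=&c_=&c_U
\end{array}
\]
Each bit of $U$ and $V$ is the output of a logic gate that reads the phase and the three candidate bits in its row, and selects according to the table. Consequently, if the prescribed entries for all played modes are settled on a common vertex, the register is settled on that vertex.

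\medskip\noindent\textbf{The phase.}
A reader outside the part of the phase node reads the tuple $(q,c_U,c_V,c_E,c_=,c_s)$. For such a tuple, let $f=0$ if $q$ is not outer. Otherwise, let $f=1$ or $f=-1$ according to whether the test of the mode of $q$ is $1$ or $0$. Write $e(q)=q/\|q\|$ and $(a_1,a_2)^\perp=(-a_2,a_1)$. The \emph{target} of the tuple is
\[\Phi=\begin{cases}(-2,0)&\text{if $q$ is right and $c_s=1$,}\\e(q)+f\,e(q)^\perp&\text{otherwise.}\end{cases}\]
For playing $q'\in Q$, the phase node earns $-\E\|q'-\Phi\|^2$. This completes the network.

\begin{lemma}\label{lem:loop}
In every $\eta$-equilibrium, $\bar U$ or $\bar V$ is settled on a solution of the $\EOL_{m,\lambda}$ instance.
\end{lemma}
\begin{proof}
Let $\bar q=\E\Phi$, a point of the disk of radius $2$. Up to an additive constant, the phase node earns $-\|q'-\bar q\|^2$. So every point of its support $Q^*$ is within $\sqrt{\gamma^2/4+\eta}\le\gamma$ of $\bar q$. Recall that the reader only plays tuples with $q\in Q^*$, and that they agree with all settled bits.

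\medskip\noindent\emph{Step 1: if some point of $Q^*$ is right, then $c_s$ is settled on $0$.}
In this case $\bar q_1>-1/4-\gamma$, and all $q\in Q^*$ have $q_1>-1/4-2\gamma$. Points of modes other than $0,3,4$ have $q_1\le-\sqrt2/4$. So only the modes $0,3,4$ are played, and in these $V$ is taken from $s$ or from $\bar V$.

Suppose that $c_s$ is not settled on $0$. By (R2), $\bar V$ is settled, necessarily on $s$. Then $V$ is settled on $s$. Hence $c_V$ and $c_s$ are settled on $1$, and $c_E$ is settled on $0$. We bound the first coordinate $\Phi_1$ for each played tuple.
\begin{itemize}
\item If $q$ is right, then $\Phi_1=-2$.
\item If $q$ is neither right nor outer, then $\Phi_1=q_1/\|q\|\le-1/2$.
\item If $q$ is outer and not right, then $f=-1$ in mode $3$, where $q_2<0$, and $f=1$ in mode $4$, where $q_2\ge0$. So $\Phi_1=-(|q_1|+|q_2|)/\|q\|\le-1$.
\end{itemize}
Thus $\bar q_1\le-1/2$, a contradiction.

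\medskip\noindent\emph{Step 2: $f$ takes both values $\pm1$, and the played modes lie in a cyclically consecutive pair from $1,\dots,8$.}
By Step~1, every played tuple has $\Phi=e(q)+f\,e(q)^\perp$. Some point of $Q^*$ has a nonzero mode. Otherwise all its points would be right and $V$ would be settled on $s$, so that $c_s$ would be settled on $1$. Therefore $\|\bar q\|\ge1/8-\gamma\ge1/10$. For $q\in Q^*$ it follows that $\|e(q)-e(\bar q)\|\le2\gamma/\|\bar q\|\le20\gamma$. Taking expectations,
\[\big\|\bar q-e(\bar q)-(\E f)\,e(\bar q)^\perp\big\|\le40\gamma.\]
The component along $e(\bar q)$ gives $\|\bar q\|\ge0.96$, so all points of $Q^*$ are outer. The orthogonal component gives $|\E f|\le0.04$, so $f$ takes both values. The angles of the points of $Q^*$ differ by less than $3^\circ$, which gives the claim on modes.

\medskip\noindent\emph{Step 3: the eight pairs.}
By Step~2, the tests of the two modes in the pair are not settled on a common value. We show that this is only possible at a solution.
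\begin{itemize}
\item \emph{Pairs $\{8,1\}$ and $\{4,5\}$.} In the first pair, both tests are $c_U$, and $U$ is taken from $\bar U$. If $c_U$ is not settled on $0$, then $\bar U$ is settled by (R2). Hence so is $U$, and $c_U$ is settled on $1$ by (R1). So this pair is impossible. The same argument for $V$ excludes $\{4,5\}$.

\item \emph{Pairs $\{2,3\}$ and $\{6,7\}$.} Both tests are $c_E$ in the first pair, and both are $c_=$ in the second. Suppose that the test is not settled on $0$. By (R2), $\bar U$ and $\bar V$ are settled, say on $u$ and $v$. The comparisons in the test are then settled, necessarily on $1$. So $(u,v)$ is an edge in the first case, and $u=v$ in the second. In either case both modes prescribe $u$ for $U$ and $v$ for $V$. By (R1), the test is settled on $1$. These pairs are impossible too.

\item \emph{Pairs $\{5,6\}$ and $\{7,8\}$.} In the first pair the tests are $c_V$ and $c_=$. If $c_V$ is settled on $0$, so is $c_=$. Otherwise $\bar V$ is settled, both registers are settled on its value, and both tests are settled on $1$. So this pair is impossible, and by symmetry so is $\{7,8\}$.

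\item \emph{Pair $\{1,2\}$.} The tests are $c_U$ and $c_E$. The bit $c_U$ is not settled on $0$, since otherwise both tests would be. So $\bar U$ is settled on some $u$. Then $U$ and $V$ are settled on $u$ and $S(u)$, and $c_U$ and $c_V$ are settled on $1$. Now $c_E$ is settled, and it must be settled on $0$. Thus $(u,S(u))$ is not an edge, and $u$ is a solution.

\item \emph{Pair $\{3,4\}$.} In the same way, $\bar V$ is settled on some $v$, the bit $c_V$ is settled on $1$, and $c_E$ is settled on $0$, so $(P(v),v)$ is not an edge. If $v\ne s$, then $v$ is a solution. Suppose that $v=s$, so that $c_s$ is settled on $1$. As $f$ takes both values, both modes are played. The angles of $Q^*$ are therefore within $3^\circ$ of $0^\circ$, and its points are right. This contradicts Step~1.\qedhere
\end{itemize}
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{theorem}\label{thm:lower}
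Let $\ell\ge C\log N$ be an integer, where $C$ is a sufficiently large constant. If $k=2$, assume also that $\ell\le N$. Then $\Nash_{k,N,2^{-\ell}}$ and $\Supp_{k,N,\ell}$ both have randomized communication complexity $\Omega(N^k\ell)$.
\end{theorem}
\begin{proof}
Take $m=k\lfloor\log(N/C_1)\rfloor$ and $\lambda=\lfloor c\ell\rfloor$, for a large constant $C_1$ and a small constant $c$. Then $M=\Theta(N^k)$. Choosing $C$ large in terms of $c$ ensures $\lambda\ge\max\{2m,\lambda_0\}$.

Our network has $2(2D+1)$ table gates. Their readers and table nodes contribute $O(2^{m/k})$ actions to each part, and every other node has $O(1)$ actions. The number of nodes is at most $K$, where $K=O(\lambda)=O(cN)$ if $k=2$, and $K=O(m)=O(\log N)$ if $k\ge3$. So for suitable $C_1$ and $c$, each part has at most $N-K$ actions. The weight and $1/\eta$ are both $2^{O(\lambda)}$. Lemma~\ref{lem:embed} therefore gives a game with $\eps_*\ge2^{-O(\lambda)}\ge2^{-\ell}$, if $c$ is small enough.

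The payoffs of player $1$ depend only on Alice's input, those of player $2$ only on Bob's, and all others are fixed. Alice and Bob round the payoffs to multiples of $2^{-\ell}$ and run a protocol for either problem on the rounded game. Alice simulates player $1$, and Bob simulates the rest. They read the bits of $\bar U$ and $\bar V$ from their outputs by the rule of Lemma~\ref{lem:embed}, and they announce these $2m$ bits. If the protocol succeeds, then by Lemma~\ref{lem:loop} one of the two announced vertices is a solution.

To find out which one, they evaluate $O(1)$ pointers. For each pointer, Alice sends her share to accuracy $\tau/100$ and Bob announces the vertex, at a cost of $O(\lambda)$ bits. By Theorem~\ref{thm:eol}, the original protocol uses at least $M\lambda-O(\lambda)=\Omega(N^k\ell)$ bits.
\end{proof}

The last ingredient accounts for the term $N\log\frac1\eps$ in Theorem~\ref{thm:approx}.

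\begin{lemma}\label{lem:output}
If $\eps\le2^{-N^2}$, then $\CC(\Nash_{2,N,\eps})=\Omega(N\log\frac1\eps)$.
\end{lemma}
\begin{proof}
Bob earns $1$ if the two actions differ, and $0$ otherwise. Alice's matrix is diagonal, with $a_1=1$ and with $a_2,\dots,a_N$ arbitrary multiples of $\eps^{1/4}$ in $[1/2,1]$. Let $(x,y)$ be an $\eps$-Nash equilibrium. Let $(x',y')$ be the $\delta$-well-supported profile of Proposition~\ref{prop:prune}, where $\delta=3\sqrt\eps<1/(4N)$.

Row $i$ earns $a_iy'_i$, and the best row earns at least $1/(2N)$. So the support of $x'$ is contained in that of $y'$. If some $x'_j$ were zero, every column $i$ that Bob plays would have $x'_i\le\delta$, and $x'$ would sum to at most $N\delta<1$. Hence $x'$ has full support. It follows that $|a_iy'_i-y'_1|\le\delta$ and $y'_i\ge1/(4N)$ for all $i$. Therefore
\[|a_i-y_1/y_i|=O(N\sqrt\eps)<\eps^{1/4}/2,\]
and Bob's output determines Alice's input. She has $(1/\eps)^{\Omega(N)}$ possible inputs. Bob's input is fixed, so for fixed coins his output is determined by the transcript. The bound follows by counting transcripts.
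\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:exact}, \ref{thm:approx}, and~\ref{thm:many}]
The upper bounds are Lemmas~\ref{lem:trivial} and~\ref{lem:cubic}. Neither problem becomes easier when the precision increases. For the lower bounds, apply Theorem~\ref{thm:lower} with $\ell=L$ or $\ell=\lfloor\log\frac1\eps\rfloor$, replacing $\ell$ by $\min\{\ell,N\}$ when $k=2$. This gives every claim except the term $N\log\frac1\eps$ of Theorem~\ref{thm:approx}. That term exceeds the first one only when $\log\frac1\eps>N^2$, and then Lemma~\ref{lem:output} applies.
\end{proof}

\section{Conclusion}

We determined, up to constant factors, the communication needed to find the supports of an exact Nash equilibrium, or an approximate equilibrium, for every fixed number of players and every precision above a constant multiple of $\log N$ bits. For two players the cost of the supports stops growing at $\Theta(N^3)$ (Theorem~\ref{thm:exact}). For three or more it is proportional to the length of the input (Theorem~\ref{thm:many}).

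Our two-player construction spends $\Theta(\lambda)$ actions of each player on digits. This leaves the case of very unequal action sets unclear.

\begin{open}
What is the communication complexity of finding the supports of an exact equilibrium of an $N_1\times N_2$ game with real payoffs, when $N_1$ is much smaller than $N_2$?
\end{open}

The hard instances rely on the players mixing independently. We do not know whether precision is as costly when they may correlate.

\begin{open}
Does finding the support of an exact correlated equilibrium of an $N\times N$ game with real payoffs require $N^{2+\Omega(1)}$ bits of communication?
\end{open}

\end{document}
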